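\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title[Families of curves over open Riemann surfaces]{Geometric Shafarevich finiteness and Gromov's Oka principle for families of curves over open Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

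\begin{abstract}
We prove a quantitative Shafarevich theorem for families of pointed curves of arbitrary type over Riemann surfaces with boundary. We also characterize the surface bundles for which Gromov's Oka principle holds.
\end{abstract}

\maketitle

\section{Introduction}

The geometric Shafarevich conjecture, proved by Par\v{s}in \cite{Par} and Arakelov \cite{Ara}, says that a compact Riemann surface with finitely many punctures carries only finitely many non-isotrivial smooth families of curves of a given genus $g\geq2$. Imayoshi--Shiga \cite{IS} and McMullen \cite{McM} gave proofs based on Teichm\"uller theory. Caporaso \cite{Cap} and Heier \cite{Hei} bounded the number of families.

If the base has holes instead of punctures, families move in infinite-dimensional spaces, and one counts their topological types instead. The count now depends strongly on the conformal structure. It measures the failure of Gromov's Oka principle \cite{Gro}, which would make every smooth bundle holomorphic. This leads to two problems, studied by J\"oricke \cite{Jo1,Jo2}: to bound the number of irreducible holomorphic bundles by conformal invariants of the base, and to find the smooth bundles that can be made holomorphic for every conformal structure. For maps to the twice punctured plane and for torus bundles, she proved bounds that are exponential in an extremal length of the base \cite{Jo1}. She solved the second problem for such maps, and for torus bundles over a torus with a hole \cite{Jo2}. In these cases the relevant Teichm\"uller space has dimension one. We treat both problems for fibers of every type.

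Let $\Sigma$ be a closed oriented surface of genus $g$ with $n$ unordered marked points, and assume that
\[
\xi:=3g-3+n\geq1 .
\]
Denote its Teichm\"uller space by $\cT$ and its mapping class group by $\Mod$. Smooth bundles with fiber $\Sigma$ over an open surface $X$ with fundamental group $\Gamma$ are classified by conjugacy classes of homomorphisms $\rho\colon\Gamma\to\Mod$. Given a complex structure on $X$, we say that $\rho$ is \emph{holomorphic} if it is the monodromy of a holomorphic family of curves of type $(g,n)$. Equivalently, there is a $\rho$-equivariant holomorphic map from the universal cover of $X$ to $\cT$. We say that $\rho$ is \emph{irreducible} if its image preserves no nonempty multicurve.

\begin{thm}[Finiteness]\label{thm_count}
There is a constant $C=C(g,n)$ with the following property. Let $X=\bH/\Gamma$ be a hyperbolic Riemann surface. Suppose that $\Gamma$ has generators $\gamma_1,\dots,\gamma_k$ which all move some point of $\bH$ by at most $L$. Then the number of conjugacy classes of irreducible holomorphic homomorphisms $\Gamma\to\Mod$ is at most
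\begin{equation}\label{eq_count}
\big(C\,e^{2\xi(2\xi+1)L}\big)^k .
\end{equation}
The same bound holds with $L$ replaced by $\pi\lambda$, where $\lambda$ is the largest extremal length of the annuli $\bH/\langle\gamma_i\rangle$ and $\bH/\langle\gamma_i\gamma_j\rangle$, $i\neq j$.
\end{thm}

For the second problem, let $X$ be an oriented surface of genus $h$ with $m\geq1$ ends, where $2h-2+m>0$. A complex structure on $X$ has \emph{thick ends} if it makes $X$ the interior of a compact bordered Riemann surface. We say that $\rho$ has the \emph{Gromov--Oka property} if it is holomorphic for every such structure.

Let $\cF\to\cT_{h,m}$ be the Bers fiber space \cite{Bers}. The group $\Gamma$ acts on $\cF$, and the fiber $\bH_\tau$ over $\tau$ is the universal cover of the punctured curve $X_\tau$ that $\tau$ represents. For a multicurve $c$ on $\Sigma$, let $\cS_c$ be the Teichm\"uller space of the nodal surface obtained by collapsing $c$. Thus $\cS_\emptyset=\cT$, and the stabilizer of $c$ in $\Mod$ acts on $\cS_c$.

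\begin{thm}[The Gromov--Oka property]\label{thm_Oka}
There is a complex structure $X_0$ with thick ends on $X$, depending only on $(g,n,h,m)$, such that the following conditions are equivalent for every $\rho\colon\Gamma\to\Mod$.
\begin{enumerate}
\item[(a)] $\rho$ has the Gromov--Oka property.
\item[(b)] $\rho$ is holomorphic on $X_0$.
\item[(c)] There are a $\rho$-invariant multicurve $c$ and a $\rho$-equivariant holomorphic map $\cF\to\cS_c$.
\end{enumerate}
If $h\geq\xi$, they are also equivalent to:
\begin{enumerate}
\item[(d)] There is a $\rho$-invariant multicurve $c$ such that a subgroup of finite index in $\rho(\Gamma)$ consists of products of powers of Dehn twists about components of $c$.
\end{enumerate}
\end{thm}

So a single conformal structure detects the Gromov--Oka property. The two theorems also show that only finitely many irreducible classes of a given type have this property. In particular, each of them has a finite orbit under the mapping class group of $X$.

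Irreducibility cannot be dropped from Theorem \ref{thm_count}, and the exponential dependence on $L$ cannot be improved (Example \ref{ex_annulus}). Unlike \cite{Jo1}, we do not compute the multiplicative constant. The hypothesis $h\geq\xi$ in Theorem \ref{thm_Oka} is sharp for $\xi\leq2$ (Example \ref{ex_push}). We do not know the optimal threshold for larger $\xi$.

Theorem \ref{thm_Oka} rests on a statement about algebraic bases. Call $\tau\in\cT_{h,m}$ \emph{very general} if its image in the moduli space lies on no proper subvariety defined over $\overline\bQ$.

\begin{thm}[Families over a very general curve]\label{thm_general}
Let $\tau_0$ be very general, let $\rho\colon\Gamma\to\Mod$ preserve a multicurve $c$, and let $f\colon\bH_{\tau_0}\to\cS_c$ be a $\rho$-equivariant holomorphic map. Then $f$ extends to a $\rho$-equivariant holomorphic map $\cF\to\cS_c$. If $f$ is not constant, then
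\begin{equation}\label{eq_dim}
\dim\cS_c\geq h+1 .
\end{equation}
\end{thm}

For example, a non-isotrivial smooth family of curves of genus $g\geq2$ over a very general curve of genus $h$ satisfies $3g\geq h+4$. This may be compared with the bound $g\geq\sqrt{h+1}$ that Landesman--Litt \cite{LL} obtained by Hodge theory.

Several ingredients of the proofs are known. The lower bound for the systole in Theorem \ref{thm_count} is McMullen's argument \cite{McM}, which already yields qualitative finiteness. We make it quantitative with Minsky's product region theorem and a count of simple curves. Inequality \eqref{eq_dim} combines Arakelov's positivity theorem with a count of sections of a normal sheaf, of the kind used by Sernesi \cite{Ser} and, in dual form, in \cite{LL}. The main difficulty in Theorem \ref{thm_Oka} is that infinitely many reducible classes are holomorphic on any surface with thick ends. We therefore work modulo Dehn twists. We shrink the holes to punctures, pass to a limiting family of nodal curves, and recover all the twists afterwards by smoothing the nodes.

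Section 2 collects the Teichm\"uller theory that we need and proves Theorem \ref{thm_count}. Section 3 proves Theorem \ref{thm_general}. Section 4 contains the examples and the proof of Theorem \ref{thm_Oka}.

\medskip
\noindent\textbf{Notation and conventions.}
\begin{itemize}
\item A \emph{curve on $\Sigma$} is an isotopy class of essential, non-peripheral simple closed curves in the complement of the marked points. A \emph{multicurve} is a set of pairwise disjoint curves. It may be empty, and it has at most $\xi$ elements.
\item Hyperbolic metrics have curvature $-1$. The Teichm\"uller distance is $d_T=\frac12\log K$, where $K$ is the extremal dilatation.
\item The extremal length of an annulus is the reciprocal of its modulus. For $\bH/\langle\gamma\rangle$ it equals $|\gamma|/\pi$, where $|\gamma|$ is the translation length of $\gamma$.
\item The constants $C_1,C_2,\dots$ depend only on $(g,n)$.
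\end{itemize}

\section{Holomorphic maps to Teichm\"uller space}

This section proves Theorem \ref{thm_count} and recalls the deformation space of a nodal surface. General references are \cite{ACG,FM}.

\subsection{Lengths of curves}
For $y\in\cT$, let $\ell_\alpha(y)$ be the hyperbolic length of the curve $\alpha$, and let $\sys(y)$ be the smallest of these lengths. By the collar lemma, there is a constant $\epsilon_0\in(0,1)$ such that curves of length less than $\epsilon_0$ do not cross each other. By a theorem of Bers, every $y$ has a pants decomposition whose curves have length at most $C_1$. We call it a \emph{short} pants decomposition.

Royden's theorem \cite{Roy} identifies $d_T$ with the Kobayashi distance. Wolpert's inequality \cite{Wol} states that $\ell_\alpha(y')\leq e^{2d_T(y,y')}\ell_\alpha(y)$. Hence, if $\Omega$ is a simply connected hyperbolic Riemann surface and $f\colon\Omega\to\cT$ is holomorphic, then
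\begin{equation}\label{eq_Schwarz}
\big|\log\ell_\alpha(f(x))-\log\ell_\alpha(f(x'))\big|\leq 2d_T(f(x),f(x'))\leq d_\Omega(x,x').
\end{equation}
If $f$ is $\rho$-equivariant and $d_\Omega(x,\gamma x)\leq L$, it follows that
\begin{equation}\label{eq_distort}
\ell_{\rho(\gamma)\alpha}(f(x))\leq e^L\,\ell_{\rho(\gamma)\alpha}(f(\gamma x))=e^L\,\ell_\alpha(f(x)).
\end{equation}

Fix a point $y_0\in\cT$.

\begin{lem}\label{lem_thick}
For every $y\in\cT$ there is $\psi\in\Mod$ such that
\[
d_T(\psi y,y_0)\leq\tfrac12\log^+\big(1/\sys(y)\big)+C_2 .
\]
\end{lem}
\begin{proof}
Take Fenchel--Nielsen coordinates $(\ell_\alpha,t_\alpha)$ for a short pants decomposition of $y$. Let $c$ be the set of pants curves of length less than $\epsilon$, where $\epsilon=\epsilon(g,n)$ is small. Minsky's theorem \cite[Theorem 6.1]{Min} applies to the region where all curves of $c$ have length at most $\epsilon$. There $d_T$ agrees, up to a bounded additive error, with the sup metric on $\cS_c\times\prod_{\alpha\in c}\bH$. The first factor records the coordinates of the other pants curves. The factor indexed by $\alpha$ has coordinate $t_\alpha+i/\ell_\alpha$ and carries one half of the hyperbolic distance.

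Let $y'$ be obtained from $y$ by raising $\ell_\alpha$ to $\epsilon$ for each $\alpha\in c$ and keeping all other coordinates. Then $d_T(y,y')$ is at most $\frac12\log^+(1/\sys(y))$ plus a constant. All pants curves have length in $[\epsilon,C_1]$ on $y'$. So the image of $y'$ lies in a fixed compact subset of $\cT/\Mod$.
\end{proof}

\begin{lem}\label{lem_orbit}
For $R\geq0$, at most $C_3e^{4\xi R}$ elements $\phi\in\Mod$ satisfy $d_T(y_0,\phi y_0)\leq R$.
\end{lem}
\begin{proof}
Fix two curves $\alpha,\beta$ that fill $\Sigma$. Let $\operatorname{Ext}$ denote extremal length. By its definition and its quasi-invariance,
\[
\ell_{\phi\alpha}(y_0)^2\leq\operatorname{Area}(y_0)\operatorname{Ext}_{y_0}(\phi\alpha)\leq e^{2R}\operatorname{Area}(y_0)\operatorname{Ext}_{y_0}(\alpha),
\]
and likewise for $\beta$. The number of curves of length at most $T$ on $y_0$ is $O(T^{2\xi})$ (see \cite{Mir}). Hence there are $O(e^{4\xi R})$ possibilities for $(\phi\alpha,\phi\beta)$. The lemma follows because the stabilizer of a filling pair is finite.
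\end{proof}

\subsection{Proof of Theorem \ref{thm_count}}
Let $x\in\bH$ be moved by at most $L$ by each $\gamma_i$. Let $\rho$ be irreducible, let $f\colon\bH\to\cT$ be a $\rho$-equivariant holomorphic map, and put $y=f(x)$.

\emph{Step 1: The systole.} We claim that
\begin{equation}\label{eq_sys}
\sys(y)\geq\epsilon_0e^{-\xi L}.
\end{equation}
Suppose that a curve $\alpha$ is shorter. Let $A_j$ be the set of images of $\alpha$ under products of at most $j$ of the elements $\rho(\gamma_i)$. By \eqref{eq_distort}, every curve in $A_\xi$ has length less than $\epsilon_0$. So $A_\xi$ is a multicurve, and
\[
1=|A_0|\leq|A_1|\leq\dots\leq|A_\xi|\leq\xi .
\]
Thus $A_j=A_{j+1}$ for some $j<\xi$. Each $\rho(\gamma_i)$ maps this finite set injectively into itself, and hence permutes it. This contradicts irreducibility.

\emph{Step 2: Counting.} By \eqref{eq_sys} and Lemma \ref{lem_thick}, we may conjugate $\rho$ and translate $f$ so that $d_T(y,y_0)\leq\frac12\xi L+C_4$. By \eqref{eq_Schwarz},
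\[
d_T(y_0,\rho(\gamma_i)y_0)\leq2d_T(y,y_0)+\tfrac12L\leq(\xi+\tfrac12)L+2C_4 .
\]
Lemma \ref{lem_orbit} leaves at most $C_5e^{2\xi(2\xi+1)L}$ possibilities for each $\rho(\gamma_i)$. This proves \eqref{eq_count}.

\emph{Step 3: Extremal length.} Breuillard--Fujiwara \cite{BF} proved that there is an absolute constant $K_0$ such that every finite set $S$ of isometries of $\bH$ satisfies
\[
\inf_{x\in\bH}\max_{s\in S}d(x,sx)\leq\max_{s,t\in S}\max\{|s|,\tfrac12|st|\}+K_0 .
\]
So we may take $L=\pi\lambda+K_0+1$. The last assertion follows after enlarging $C$. \qed

\subsection{Nodal surfaces}\label{sec_nodal}
Let $c$ be a multicurve, with stabilizer $\Mod_c$. The Dehn twists about its components generate a normal subgroup $\Delta_c\simeq\bZ^c$ of $\Mod_c$. This subgroup acts freely on $\cT$, and conjugation permutes its standard generators. Put $G_c=\Mod_c/\Delta_c$. We have
\[
\cS_c=\prod_v\cT_v ,
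\]
where $\cT_v$ is the Teichm\"uller space of the component $\Sigma_v$ of $\Sigma\setminus c$, regarded as a punctured surface.

Adjoin to $\cT$ the marked nodal surfaces in which a subset of $c$ is collapsed, and divide by $\Delta_c$. The resulting space $\cQ_c$ is Bers' deformation space. We use the following properties; see \cite{HK} and \cite[Chapter XV]{ACG}.
\begin{enumerate}
\item[(Q1)] $\cQ_c$ is a complex manifold on which $G_c$ acts holomorphically. It contains $\cT/\Delta_c$ as the complement of a simple normal crossing divisor $\sum_{\alpha\in c}D_\alpha$, and $\bigcap_\alpha D_\alpha=\cS_c$. A small loop around $D_\alpha$ corresponds to the Dehn twist about $\alpha$.
\item[(Q2)] For every curve $\beta$ that does not cross $c$, the function $\ell_\beta$ is continuous on $\cQ_c$, and $D_\alpha=\{\ell_\alpha=0\}$. These functions separate the points of $\cS_c$. A subset of $\cQ_c$ on which each of them is bounded is relatively compact.
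\item[(Q3)] The action of $G_c$ on $\cQ_c$ is properly discontinuous.
\end{enumerate}
Property (Q2) is read off from the extended Fenchel--Nielsen coordinates. For (Q3), take a finite system $\mathcal B$ of curves that fills $\Sigma\setminus c$. If $z$ and $\phi z$ lie in a given compact set, the collar lemma bounds the intersection numbers between $\mathcal B$ and $\phi^{-1}\mathcal B$. This leaves finitely many possibilities for $\phi\in G_c$.

\section{Families over a very general curve}

In this section we prove Theorem \ref{thm_general}.

\subsection{Rigidity and extension}
We use three classical facts about a Teichm\"uller space $\cT'$ of finite type. Here $B$ denotes a compact Riemann surface with finitely many punctures.
\begin{enumerate}
\item[(T1)] Two nonconstant holomorphic maps from the universal cover of $B$ to $\cT'$ that are equivariant for the same monodromy are equal \cite{IS}.
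\item[(T2)] The moduli map of a holomorphic family over $B$ extends across the punctures to the Deligne--Mumford compactification. Hence the family is algebraic \cite{Ima}.
\item[(T3)] $\cT'$ is a bounded domain, and it has a continuous negative plurisubharmonic function $u$ such that $\{u\leq-\epsilon\}$ is compact for all $\epsilon>0$ \cite{Kru}.
\end{enumerate}

\begin{lem}\label{lem_extend}
Let $A$ be a proper analytic subset of a connected complex manifold $Y$. Every holomorphic map $\Phi\colon Y\setminus A\to\cT'$ extends to a holomorphic map $Y\to\cT'$.
\end{lem}
\begin{proof}
The negative function $u\circ\Phi$ extends to a plurisubharmonic function on $Y$. By the maximum principle, the extension is negative everywhere. By upper semicontinuity, $\Phi$ takes values in a compact subset of $\cT'$ near each point of $A$. Now apply the Riemann extension theorem.
\end{proof}

\subsection{Arakelov positivity}
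Let $\overline\cM$ be a moduli stack of stable pointed curves, with boundary $\partial$.

\begin{lem}\label{lem_Arakelov}
Let $B$ be a smooth projective curve, and let $\phi\colon B\to\overline\cM$ classify a non-isotrivial family whose general fiber is smooth. Then $E=\phi^*\Omega_{\overline\cM}(\log\partial)$ is nef, and every invertible subsheaf of $E^\vee$ has negative degree.
\end{lem}
\begin{proof}
Let $a\colon S\to B$ be the family and $P$ the sum of its marked sections. The surface $S$ has at most rational double points. The line bundle $\mathcal L=\omega_{S/B}(P)$ is nef and big (\cite{Ara}, \cite{Cor}, \cite[Chapter XIV]{ACG}), and $E=a_*(\omega_{S/B}\otimes\mathcal L)$.

Let $M$ be a line bundle of nonnegative degree on $B$. Kawamata--Viehweg vanishing gives $H^1(S,\omega_S\otimes\mathcal L\otimes a^*M)=0$. By the Leray spectral sequence, $H^1(B,\omega_B\otimes E\otimes M)=0$. By Serre duality, $\operatorname{Hom}(M,E^\vee)=0$. This proves the second assertion. It holds after every finite base change, so $E$ is nef.
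\end{proof}

\subsection{Proof of Theorem \ref{thm_general}}
Write $f=(f_v)$ according to the decomposition $\cS_c=\prod_v\cT_v$.

\emph{Step 1: Separate the components.}
Let $\Lambda_v$ be the group of pure mapping classes of $\Sigma_v$ that act trivially on the first homology modulo $3$ of its compactification. It acts freely on $\cT_v$, and $M_v=\cT_v/\Lambda_v$ is a quasi-projective fine moduli space defined over $\overline\bQ$. Choose a normal subgroup $\Gamma'\subset\Gamma$ of finite index that preserves each $\Sigma_v$ and acts on it through a homomorphism $\rho_v\colon\Gamma'\to\Lambda_v$. Put $X'=\bH_{\tau_0}/\Gamma'$.

If $\rho_v$ is trivial, then $f_v$ is a bounded holomorphic map on the algebraic curve $X'$, so it is constant. If $\rho_v$ is nontrivial, then no $\rho_v$-equivariant map is constant. Let $I$ be the set of indices of the second kind. It is $\Gamma$-invariant, so there is an equivariant decomposition $\cS_c=\cS_I\times\cS'$ with $\cS_I=\prod_{v\in I}\cT_v$. The $\cS'$-component of $f$ is constant, and its value is fixed by $\Gamma$. It therefore suffices to extend $f_I=(f_v)_{v\in I}$.

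\emph{Step 2: Spread out.}
Let $\overline X$ and $\overline X{}'$ be the smooth compactifications of $X_{\tau_0}$ and $X'$. Write $D=\overline X\setminus X_{\tau_0}$, and let $p\colon\overline X{}'\to\overline X$ be the Galois cover. By (T2), each $f_v$ descends to a morphism $X'\to M_v$. Because of the level structure, the corresponding family has stable reduction. So it defines a morphism $\phi_v\colon\overline X{}'\to\overline\cM_v$ to the stack of stable curves.

Let $M$ be the level $3$ quotient of $\cT_{h,m}$. The pointed curve $(\overline X,D)$ with its level structure, the cover $p$, and all these morphisms are defined over a subfield of $\bC$ that is finitely generated over $\overline\bQ$. Spread them out over a smooth irreducible $\overline\bQ$-variety $W$ with this function field. The original data form the fiber at a complex point $w$ above the generic point of $W$. Since $\tau_0$ is very general, the classifying morphism $W\to M$ is dominant. After shrinking $W$, it is smooth, and both pointed curves vary in smooth families.

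\emph{Step 3: Extend over the Bers fiber space.}
Let $\widetilde W$ be the connected component of $W(\bC)\times_M\cT_{h,m}$ that contains $(w,\tau_0)$. Monodromy is locally constant up to conjugation. Hence at each point $(w',\tau)\in\widetilde W$ the covering curve is $\bH_\tau/\Gamma'$, and its map to $M_v$ has a $\rho_v$-equivariant lift $\bH_\tau\to\cT_v$.

There is a dense Zariski open subset of $M$ over which $W(\bC)\to M$ is a topological fiber bundle \cite{Ver}. Its preimage $\cT^o\subset\cT_{h,m}$ is the complement of a proper analytic subset, so it is connected and dense. The image of $\widetilde W$ in $\cT_{h,m}$ is open and therefore meets $\cT^o$. By path lifting, it contains $\cT^o$. Since $\widetilde W\to\cT_{h,m}$ is a submersion, it has a holomorphic section over a small ball around each point of $\cT^o$. Over such a ball we obtain $\rho_v$-equivariant holomorphic maps from $\cF$ to $\cT_v$.

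For $v\in I$ these maps agree on overlaps, by (T1). By Lemma \ref{lem_extend}, they extend to a $\Gamma'$-equivariant holomorphic map
\[
\Phi\colon\cF\longrightarrow\cS_I .
\]
For $\gamma\in\Gamma$, the map $\rho(\gamma)^{-1}\circ\Phi\circ\gamma$ is again $\Gamma'$-equivariant, because $\Gamma'$ is normal. By (T1), it equals $\Phi$ on every fiber. Thus $\Phi$ is $\Gamma$-equivariant. For the same reason $\Phi$ restricts to $f_I$, and near the fiber over $\tau_0$ it agrees with the map given by a local section of $W\to M$ through $w$. This proves the first assertion.

\emph{Step 4: The differential of $\Phi$.}
Assume that $f$ is not constant, so that $I\neq\emptyset$. Inequality \eqref{eq_dim} is trivial for $h=0$, so let $h\geq1$. Let $\cE$ be the restriction to $\overline X$ of the tangent bundle of the universal curve over $M$, logarithmic along the marked sections. There is an exact sequence
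\begin{equation}\label{eq_univ}
0\longrightarrow T_{\overline X}(-D)\longrightarrow\cE\longrightarrow V\otimes\cO_{\overline X}\longrightarrow0,\qquad V=T_{\tau_0}\cT_{h,m}.
\end{equation}
Its connecting map is the Kodaira--Spencer isomorphism $V\to H^1(T_{\overline X}(-D))$. Hence $H^0(\cE)=0$.

The family of covers $p$ is branched only along the marked sections. So $p^*\cE$ is the logarithmic tangent bundle of the covering family, restricted to $\overline X{}'$. The logarithmic differentials of the spread-out maps $\phi_v$ give a morphism
\begin{equation}\label{eq_diff}
p^*\cE\longrightarrow\bigoplus_{v\in I}\phi_v^*T_{\overline\cM_v}(-\log\partial),
\end{equation}
which is induced by $d\Phi$ over $X'$. Since $\Phi$ is $\Gamma$-equivariant, the kernel of \eqref{eq_diff} is Galois invariant. By descent at the generic point, it equals $p^*U$ for a subbundle $U\subset\cE$.

Put $Q=\cE/U$ and $q=\operatorname{rank}Q$. Then $p^*Q$ is a subsheaf of the right-hand side of \eqref{eq_diff}, so $q\leq\dim\cS_c$. Since $f_I$ is not constant, $T_{\overline X}(-D)$ injects into $Q$. Let $Q_1\subset Q$ be its saturation. Lemma \ref{lem_Arakelov} gives
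\begin{equation}\label{eq_degrees}
\deg Q\leq0,\qquad\deg Q_1\leq-1 .
\end{equation}

\emph{Step 5: Count sections.}
Let $N=Q/T_{\overline X}(-D)$. From \eqref{eq_univ} we get an exact sequence
\[
0\longrightarrow U\longrightarrow V\otimes\cO_{\overline X}\longrightarrow N\longrightarrow0 .
\]
Thus $N$ is globally generated. Since $H^0(U)\subset H^0(\cE)=0$, we have $h^0(N)\geq\dim V=3h-3+m$.

The torsion subsheaf of $N$ has length $\deg Q_1+2h-2+m$. The quotient $N'=Q/Q_1$ is a globally generated bundle of rank $q-1$ and degree $e=\deg Q-\deg Q_1\geq0$. We claim that
\[
h^0(N')\leq q-1+\max\{e-1,0\}.
\]
This is clear if $q=1$. Otherwise, $q-2$ general sections span a trivial subbundle of $N'$ with quotient $\det N'$. Since $h\geq1$, we have $h^0(\det N')\leq\max\{e,1\}$, and the claim follows. Together with \eqref{eq_degrees}, this yields
\[
3h-3+m\leq(2h-2+m)+(q-1)+\max\{\deg Q-1,\deg Q_1\}\leq2h-4+m+q .
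\]
Hence $q\geq h+1$, which proves \eqref{eq_dim}. \qed

\section{The Gromov--Oka property}

\subsection{Examples}
Two examples explain the shape of the main theorems.

\begin{exmp}[\emph{Annuli}]\label{ex_annulus}
Let $X$ be an annulus whose closed geodesic has length $L$. By Proposition \ref{prop_smooth} below, every power of a Dehn twist is the monodromy of a holomorphic family over $X$. So there are infinitely many reducible holomorphic classes.

Now let $\phi$ be a pseudo-Anosov class with Teichm\"uller translation length at most $L/2$. The quotient of its Teichm\"uller disc by $\langle\phi\rangle$ is an annulus whose modulus is at least that of $X$. Hence $\phi$ is holomorphic on $X$. The number of conjugacy classes of such $\phi$ grows exponentially in $L$ \cite{Vee}.
\end{exmp}

\begin{exmp}[\emph{Point pushing}]\label{ex_push}
Take $(g,n)=(h,m+1)$, and let $\rho$ be the point-pushing homomorphism. The Bers isomorphism $\cF\simeq\cT_{h,m+1}$ \cite{Bers} shows that $\rho$ satisfies condition (c) of Theorem \ref{thm_Oka}. Its image is a nonabelian free group, so it does not satisfy (d). For $(h,m)=(0,3)$ and $(h,m)=(1,1)$ we have $\xi=h+1$.
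\end{exmp}

\subsection{Smoothing the nodes}
Over a surface with thick ends, Dehn twists cause no obstruction.

\begin{prop}\label{prop_smooth}
Let $Y$ be an open Riemann surface with fundamental group $\Gamma$. Let $X\Subset Y$ be a domain whose inclusion induces an isomorphism of fundamental groups. Suppose that $\rho\colon\Gamma\to\Mod_c$ admits an equivariant holomorphic map $f\colon\widetilde Y\to\cS_c$. Then $\rho$ is holomorphic on $X$.
\end{prop}
\begin{proof}
We may assume that $c\neq\emptyset$. Let $\overline\rho\colon\Gamma\to G_c$ be the induced homomorphism.

\emph{Step 1: Move off the divisor.}
Consider the holomorphic fiber bundle $Z=(\widetilde Y\times\cQ_c)/\Gamma$ over $Y$, and the finite covering
\[
b\colon Y_c=(\widetilde Y\times c)/\Gamma\longrightarrow Y .
\]
The map $f$ defines a section $s$ of $Z$. The pullbacks under $f$ of the normal bundles of the $D_\alpha$ descend to a line bundle $\nu$ on $Y_c$. Every component of $Y_c$ is an open Riemann surface, so $\nu$ has a nowhere vanishing holomorphic section $\eta$.

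Since the $D_\alpha$ cross normally, the map $s^*T_{Z/Y}\to b_*\nu$ is surjective. As $Y$ is Stein, $\eta$ lifts to a vertical vector field along $s(Y)$. By Siu's theorem \cite{Siu}, $s(Y)$ has a Stein neighborhood, and the lift extends to a vertical holomorphic vector field on it. Flow for a small time $t>0$. This gives a holomorphic section $s_t$ of $Z$ near the closure of $X$. If $z_\alpha$ is a local equation of $D_\alpha$, then
\[
z_\alpha\circ s_t=t\,dz_\alpha(\eta)+O(t^2).
\]
By compactness, $s_t(X)$ misses the divisor for small $t$.

The section $s_t$ corresponds to a $\overline\rho$-equivariant holomorphic map $\overline F\colon\widetilde X\to\cT/\Delta_c$. Lift it to $F\colon\widetilde X\to\cT$. Since $\Delta_c$ acts freely, $F$ is equivariant for a unique lift $\rho_\eta\colon\Gamma\to\Mod_c$ of $\overline\rho$. Thus $\rho_\eta$ is holomorphic on $X$.

\emph{Step 2: Adjust the twists.}
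Two lifts of $\overline\rho$ differ by a cocycle with values in $\Delta_c$, and they are conjugate if this cocycle is a coboundary. By Shapiro's lemma,
\[
H^1(\Gamma,\Delta_c)=H^1(Y_c,\bZ).
\]
Since $Y_c$ is Stein, every element of this group is the winding class $[u]$ of a holomorphic function $u\colon Y_c\to\bC^*$. It therefore suffices to show that $\rho_{u\eta}$ and $\rho_\eta$ differ by $[u]$, up to a sign fixed by orientation conventions.

Let $\overline F{}'$ be the map obtained from $u\eta$, with the same small $t$. Choose a branch $\log u_\alpha$ of $\log u$ on each $\widetilde X\times\{\alpha\}$. For $x\in\widetilde X$, join $\overline F(x)$ to $\overline F{}'(x)$ by a path in a small polydisc around $f(x)$ that avoids the divisor and along which each $\log z_\alpha$ changes by $\log u_\alpha(x)+O(t)$. The homotopy class of this path is independent of the coordinates and varies continuously with $x$. Lifting the paths with initial points $F(x)$ gives a lift of $\overline F{}'$.

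For $\gamma\in\Gamma$, the path at $\gamma x$ and the translate of the path at $x$ differ by a loop. Its winding number around $D_{\rho(\gamma)\alpha}$ is
\[
\frac1{2\pi i}\big(\log u_{\rho(\gamma)\alpha}(\gamma x)-\log u_\alpha(x)\big).
\]
These integers form a cocycle representing $[u]$. By (Q1), they also give the difference of the two monodromies.
\end{proof}

\subsection{Shrinking the holes}
Fix $\tau_0\in\cT_{h,m}$. For $j\geq1$, let $X_j\subset X_{\tau_0}$ be the complement of the closed cusp neighborhoods bounded by horocycles of length $1/j$. We regard $X_j$ as a complex structure with thick ends on $X$.

\begin{prop}\label{prop_limit}
There is an index $j_0$ with the following property. If $\rho\colon\Gamma\to\Mod$ is holomorphic on $X_{j_0}$, then there are a $\rho$-invariant multicurve $c$ and a $\rho$-equivariant holomorphic map $\bH_{\tau_0}\to\cS_c$.
\end{prop}
\begin{proof}
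The preimages $\Omega_j\subset\bH_{\tau_0}$ of the $X_j$ are simply connected domains that increase to $\bH_{\tau_0}$. Suppose that the assertion is false. Then for every $j$ there is a homomorphism $\rho_j$ that violates the conclusion and admits an equivariant holomorphic map $f_j\colon\Omega_j\to\cT$. We may conjugate each $\rho_j$ and pass to subsequences.

Fix $x_0\in\Omega_1$ and generators $\gamma_1,\dots,\gamma_k$ of $\Gamma$. The hyperbolic distances of the $\Omega_j$ decrease with $j$. So there is a number $L$ such that $d_{\Omega_j}(x_0,\gamma_ix_0)\leq L$ for all $i$ and $j$. Put $y_j=f_j(x_0)$.

\emph{Step 1: The vanishing curves.}
There are finitely many pants decompositions up to $\Mod$. So we may assume that all $y_j$ have the same short pants decomposition $P$, that their twist angles are bounded, and that the lengths of the curves of $P$ converge. Let $c\subset P$ be the set of curves whose lengths tend to zero. The images of the $y_j$ then lie in a compact subset of $\cQ_c$.

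The lengths on $y_j$ of all curves outside $c$ have a common positive lower bound. For curves of $P$ this holds by the choice of $c$. Any other curve crosses a curve of length at most $C_1$, so the collar lemma applies. By \eqref{eq_distort}, the curves of $\rho_j(\gamma_i)c$ have lengths tending to zero. Hence $\rho_j$ preserves $c$ for large $j$. Write $\overline\rho_j\colon\Gamma\to G_c$ and $\overline f_j\colon\Omega_j\to\cQ_c$ for the induced maps.

\emph{Step 2: Convergence.}
By \eqref{eq_Schwarz}, the functions $\ell_\alpha\circ f_j$ with $\alpha\in c$ tend to zero locally uniformly. If $\beta\notin c$ does not cross $c$, the functions $\log\ell_\beta\circ f_j$ are bounded at $x_0$ and locally uniformly Lipschitz. By a diagonal argument, we may assume that they converge locally uniformly for all such $\beta$.

Let $x_j\to x$ in $\bH_{\tau_0}$. By (Q2), the sequence $\overline f_j(x_j)$ is relatively compact in $\cQ_c$. Each of its limit points lies in $\cS_c$ and has the lengths $\lim_j\ell_\beta(f_j(x))$. These lengths determine a unique point $f(x)\in\cS_c$. It follows that $\overline f_j$ converges to $f$ locally uniformly. So $f\colon\bH_{\tau_0}\to\cS_c$ is holomorphic.

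\emph{Step 3: Equivariance.}
Both $\overline f_j(x_0)$ and $\overline\rho_j(\gamma_i)\overline f_j(x_0)=\overline f_j(\gamma_ix_0)$ converge. By (Q3), $\overline\rho_j(\gamma_i)$ takes only finitely many values. After passing to a subsequence, $\overline\rho_j$ is independent of $j$, and $f$ is equivariant for it. The action of $\Mod_c$ on $\cS_c$ factors through $G_c$. Thus $f$ is $\rho_j$-equivariant, contrary to the choice of $\rho_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_Oka}}
Choose $\tau_0$ very general, and let $X_0$ be the surface $X_{j_0}$ of Proposition \ref{prop_limit}.

Clearly (a) implies (b). Proposition \ref{prop_limit} and Theorem \ref{thm_general} show that (b) implies (c).

Assume (c), and give $X$ any complex structure with thick ends. Attaching a punctured disc to each boundary circle embeds $X$ as a relatively compact domain in some $X_\tau$, with the same fundamental group. Restrict the map $\cF\to\cS_c$ to $\bH_\tau$ and apply Proposition \ref{prop_smooth}. This proves (a).

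Next assume (d). The image of $\Gamma$ in $G_c$ is finite. For each orbit of components $\Sigma_v$, Kerckhoff's theorem \cite{Ker} gives a point of $\cT_v$ that is fixed by the stabilizer of $\Sigma_v$. The translates of these points form a $\Gamma$-fixed point of $\cS_c$. The constant map with this value verifies (c).

Finally, assume (c) and $h\geq\xi$. Then $\dim\cS_c\leq\xi\leq h$. By \eqref{eq_dim}, the map $\cF\to\cS_c$ is constant on $\bH_{\tau_0}$. So $\Gamma$ fixes a point of $\cS_c$, and its image in $G_c$ is finite by (Q3). This is condition (d). \qed

\end{document}
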